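\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hi}{\mathscr{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\curl}{curl}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{asu}[thm]{Assumption}
\newtheorem{sett}[thm]{Setting}
\newtheorem{constr}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Interior-boundary conditions for planar QED]{Interior-boundary conditions for non-relativistic quantum electrodynamics in the plane}
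\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the ultraviolet cutoff from the Pauli--Fierz Hamiltonian in two space dimensions. After subtraction of an explicit constant, the Hamiltonian of finitely many particles, minimally coupled to the massless quantised Maxwell field, converges in the norm resolvent sense to a semibounded self-adjoint operator. This holds for all values of the charges and for gyromagnetic factors $|g|\le2$, with no dipole approximation and no infrared cutoff. The proof combines the factorisation behind interior-boundary conditions with an induction over momentum scales.
\end{abstract}

\maketitle

\section{Introduction}

Consider a particle of charge $e$ in $\R^d$ that is minimally coupled to the quantised radiation field. If the modes with $|k|>\Lambda$ are deleted from the vector potential, its dynamics is generated by the Pauli--Fierz Hamiltonian \cite{PF}
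\begin{equation}
H_\Lambda=(p-A_\Lambda(x))^2+H_f .
\end{equation}
The ultraviolet problem is to find numbers $E_\Lambda$ for which $H_\Lambda-E_\Lambda$ has a self-adjoint limit as $\Lambda\to\infty$. We solve it for $d=2$, the lowest dimension in which there are photons.

A computation in the vacuum indicates what the limit must look like. Normal ordering $A_\Lambda^2$ produces the constant $e^2\Lambda/4\pi$ and, among other terms, an operator $X^*$ that creates two photons. Let $L=p^2+H_f+1$, and let $\Omega$ describe a particle at rest with no photons. Then $\|L^{-s}X^*\Omega\|^2$ is a multiple of
\begin{equation}
\iint_{|k|,|k'|\le\Lambda}\frac{(k\cdot k')^2\,dk\,dk'}{|k|^3|k'|^3\,\big(|k+k'|^2+|k|+|k'|+1\big)^{2s}} .
\end{equation}
This stays bounded for $s=1$ and diverges for $s=\frac12$. One therefore expects that vectors in the domain of the limit have infinite free energy, and that their component with $n+2$ photons has a singularity prescribed by the component with $n$ photons. Such a relation is an interior-boundary condition.

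Binz and Lampart \cite{BL} gave an abstract theory of these conditions. It is built on a Dirichlet operator $G$ and a Dirichlet-to-Neumann operator $T$, which in the present case are $G=-L^{-1}X^*$ and $T=XG$, and on the factorisation
\begin{equation}\label{eq:intro}
L+X+X^*=(1-G)^*L(1-G)+T .
\end{equation}
They obtain self-adjointness when $1-G$ is invertible and $T$ is a small perturbation of the first term. Minimal coupling offers no such smallness. In the plane, the classical energy $\int|(p-A)\psi|^2+\frac1{2e^2}\int(\curl A)^2$ is homogeneous under dilations, so large fields make the interaction comparable to $L$ on every scale. For this reason we never invert $1-G$. We use \eqref{eq:intro} only to compare two cutoffs whose ratio is at most two, on vectors with a controlled number of photons. The a priori bounds needed for this come from the positivity of the magnetic kinetic energy, applied one scale at a time.

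Interior-boundary conditions were proposed for electrodynamics by Landau and Peierls \cite{LP}, and as a general remedy for ultraviolet divergences by Teufel and Tumulka \cite{TT}. For non-relativistic particles coupled \emph{linearly} to a field, the ultraviolet problem is well understood. Nelson \cite{Ne64} solved it for his model, see also \cite{GW}. Lampart and Schmidt \cite{LS} described the domain by interior-boundary conditions, and Lampart \cite{La19,La22} treated more singular couplings. For recent work that includes wave function renormalisation see \cite{FHV}.

Much less is known for minimal coupling. In three dimensions, self-adjointness at fixed cutoff is proved in \cite{Hi,HH}, and the dipole approximation can be diagonalised \cite{Ar}. Removing the cutoff from the full model is a long-standing problem \cite{Sp}. Lieb and Loss \cite{LL} showed that the self-energy is not given by perturbation theory, see also \cite{BH}, and mass renormalisation is studied in \cite{HS,Fu}. In the plane, a Laplacian with a static white noise magnetic field was renormalised by Morin and Mouzard \cite{MM}, but the quantised field is more singular and has its own dynamics. To our knowledge, no ultraviolet limit of the Pauli--Fierz Hamiltonian has been constructed beyond the dipole approximation in any dimension $d\ge2$. The present article does not settle the case $d=3$, where $L^{-1}X^*\Omega$ fails to be square integrable.

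Our main result is Theorem~\ref{thm:main}. It gives norm resolvent convergence of $H_\Lambda-E_\Lambda$ for any number of particles with arbitrary charges, with or without spin. Section~\ref{sec:frame} introduces the model and brings it into the form \eqref{eq:intro}. Section~\ref{sec:shell} estimates the contribution of one momentum shell, and Section~\ref{sec:limit} removes the cutoff. In Section~\ref{sec:ibc} we derive the interior-boundary condition for the limit. Section~\ref{sec:appl} treats electrons and Coulomb systems and shows that the condition $|g|\le2$ is needed.

\section{Framework}\label{sec:frame}

This section defines the regularised Hamiltonians and the operators $G$ and $T$.

\begin{nota}
Let $\Hi=L^2(\R^{2M})\otimes\mathcal F$, where $\mathcal F$ is the symmetric Fock space over $L^2(\R^2)$. The particles have positions $x=(x_1,\dots,x_M)$ and momenta $p=-i\nabla_x$. We set $\jp p=(1+p^2)^{1/2}$, $k^\perp=(-k_2,k_1)$ and
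\[
H_f=\int|k|\,a_k^*a_k\,dk,\qquad a_j(u)=\int\overline{u(k)}\,e^{ik\cdot x_j}a_k\,dk,\qquad \phi_j(u)=a_j(u)+a_j(u)^* .
\]
We use the standard relations $\|a_j(u)\psi\|\le\||k|^{-1/2}u\|\,\|H_f^{1/2}\psi\|$ and $\|a_j(u)^*\psi\|^2=\|a_j(u)\psi\|^2+\|u\|^2\|\psi\|^2$. The dot product is bilinear. With $L=p^2+H_f+1$, let $\Hi_s$ be the space with norm $\|\psi\|_s=\|L^{s/2}\psi\|$ and scalar product $\langle\cdot,\cdot\rangle_s$. The sesquilinear form of an operator $Y$ is written $Y(\chi,\psi)$.
\end{nota}

\begin{sett}\label{sett}
All particles have mass $\frac12$. We are given charges $e_j\in\R$, numbers $\gamma_j\in\R$, a real potential $V(x)$, and cutoffs $0\le\kappa\le1\le K<\infty$. All form factors and momentum integrals below are restricted to $\kappa<|k|\le K$. We put
\[
\rho_j(k)=\frac{e_j}{2\pi\sqrt{2|k|}},\qquad A_j=\phi_j\Big(\rho_j\frac{k^\perp}{|k|}\Big),\qquad B_j=\curl_{x_j}A_j=\phi_j(-i|k|\rho_j),
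\]
and
\begin{equation}
H_K^\kappa=\sum_{j=1}^M\big((p_j-A_j)^2-\gamma_jB_j\big)+H_f+V .
\end{equation}
The index $\kappa$ is usually omitted. The value $\kappa=0$ means that there is no infrared cutoff. A spinless particle has $\gamma_j=0$, and a particle with gyromagnetic factor $g$ and given spin direction has $\gamma_j=\pm g/2$.
\end{sett}

\begin{asu}\label{asu}
We have $|\gamma_j|\le1$ for all $j$. Moreover $V=V_1+V_2$, where $|V_1|\le C(1+p^2)^{7/8}$ as forms, and $V_2\ge0$ is globally Lipschitz continuous.
\end{asu}

We define $H_K$ by its form on the set of all $\psi$ for which $(p_j-A_j)\psi$, $H_f^{1/2}\psi$ and $V_2^{1/2}\psi$ lie in $\Hi$. This form is closed and semibounded, since $B_j$ is $H_f^{1/2}$-bounded and $V_1$ is infinitesimally form bounded by the diamagnetic inequality. If $\kappa>0$ and $V_2$ is bounded, the form domain is $\Hi_1$.

\begin{defn}\label{def:E}
Let
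\[
\bh_j(k)=\rho_j(k)\Big(\frac{k^\perp}{|k|}-\frac{i\gamma_jk}{1+|k|}\Big),\qquad w_j(k,k')=\bh_j(k)\cdot\bh_j(k').
\]
The \emph{energy renormalisation} is
\begin{equation}\label{eq:E}
E_K^\kappa=\sum_j\int\rho_j^2\Big(1-\frac{\gamma_j^2|k|}{1+|k|}\Big)dk-\Sigma_K,\qquad
\Sigma_K=2\sum_j\iint\frac{|w_j(k,k')|^2\,dk\,dk'}{|k+k'|^2+|k|+|k'|+1}.
\end{equation}
\end{defn}

\begin{rem}\label{rem:E}
For $\kappa=0$ the first term in \eqref{eq:E} equals $\frac1{4\pi}\sum_je_j^2\big((1-\gamma_j^2)K+\gamma_j^2\log(1+K)\big)$. We have $|w_j|^2\le C/(|k||k'|)$, and \eqref{eq:int} below gives $\Sigma_K\le C\log^2(1+K)$. Since $\int|k|^{-1}(1+|k+k'|^2)^{-1}dk$ is bounded in $k'$, we also have $|E_K^\sigma-E_K^\kappa|\le C\sigma$ for $\kappa\le\sigma\le1$.
\end{rem}

The spin term is removed by the transformation of Gross \cite{Gr} and Nelson \cite{Ne64}. For spinless particles this step is trivial.

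\begin{constr}
Let $\kappa>0$ and
\[
f_j(k)=-\frac{i\gamma_j\rho_j(k)}{1+|k|},\qquad U_K=\exp\sum_j\big(a_j(f_j)^*-a_j(f_j)\big),\qquad h_K=U_K^*(H_K-E_K)U_K .
\]
The unitary $U_K$ preserves $\Hi_1$. It has a strong limit $U_\infty$, since $|f_j|\le C|k|^{-3/2}$. We further set $\alpha_j=a_j(\bh_j)$ and $X_K=\sum_j\alpha_j\cdot\alpha_j$. An operator $S_K$ is called \emph{elementary} if it is of one of the two types
\[
a_j(u)\ \text{ with } |u|\le C|k|^{-1/2},\qquad\quad \int u(k)e^{ik\cdot(x_i-x_j)}dk\ \text{ with } i\ne j,\ |u|\le C|k|^{-2},
\]
where $u$ depends on $\kappa$ and $K$ only through the cutoff.
\end{constr}

\begin{lem}\label{lem:gross}
We have
\begin{gather}
\Pi_j:=U_K^*(p_j-A_j)U_K=p_j-b_j-\alpha_j-\alpha_j^*,\label{eq:Pi}\\
h_K=L+I_K+\Sigma_K+V-1,\qquad I_K=X_K+X_K^*+W_K .\label{eq:h}
\end{gather}
The components of $b_j$ are sums of elementary operators. The form $W_K(\chi,\psi)$ is a finite sum of terms $\langle p_{j,l}\chi,S_K\psi\rangle$, $\langle S_K\chi,p_{j,l}\psi\rangle$ and $\langle S_K\chi,S_K'\psi\rangle$ with elementary $S_K,S_K'$.
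\end{lem}

\begin{proof}
Put $F_x(k)=\sum_jf_j(k)e^{-ik\cdot x_j}$, so that $U_K^*a_kU_K=a_k+F_x(k)$. The commutator of $p_j$ with the exponent of $U_K$ is $-\phi_j(kf_j)$. This commutes with the exponent, because $\overline{f_j}f_i$ is real and radial. Hence $U_K^*p_jU_K=p_j-\phi_j(kf_j)$. The field $A_j$ is shifted by
\[
b_j=2\sum_{i\ne j}\gamma_i\int\frac{\rho_i\rho_j}{1+|k|}\,\frac{k^\perp}{|k|}\,\sin\big(k\cdot(x_j-x_i)\big)\,dk ,
\]
and \eqref{eq:Pi} follows. As $k\cdot\bh_j=k^2f_j$, normal ordering gives
\begin{align*}
\Pi_j^2={}&p_j^2-p_j\cdot(b_j+2\alpha_j)-(b_j+2\alpha_j^*)\cdot p_j+b_j^2+2b_j\cdot\alpha_j+2\alpha_j^*\cdot b_j+2\alpha_j^*\cdot\alpha_j\\
&+\alpha_j\cdot\alpha_j+\alpha_j^*\cdot\alpha_j^*+\phi_j(k^2f_j)+\|\bh_j\|^2 .
\end{align*}
Moreover, $U_K^*(H_f-\sum_j\gamma_jB_j)U_K$ equals
\[
H_f+\sum_j\phi_j\big(|k|f_j+i\gamma_j|k|\rho_j\big)+\sum_{i,j}\gamma_i\gamma_j\int\rho_i\rho_j\Big(\frac{|k|}{(1+|k|)^2}-\frac{2|k|}{1+|k|}\Big)e^{ik\cdot(x_i-x_j)}dk .
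\]
The terms $\phi_j(\cdot)$ cancel by the choice of $f_j$. The numbers $\|\bh_j\|^2$ and the terms with $i=j$ add up to $E_K+\Sigma_K$. The terms with $i\neq j$ have the stated form, because $e^{ik\cdot(x_i-x_j)}=\sum_l\,[p_{i,l},k_l|k|^{-2}e^{ik\cdot(x_i-x_j)}]$.
\end{proof}

\begin{defn}
The \emph{Dirichlet operator} and the \emph{Dirichlet-to-Neumann operator} are
\[
G_K=-L^{-1}X_K^*,\qquad T_K=X_KG_K .
\]
We also set $Y_K=T_K+\Sigma_K+W_K+V_1-1$.
\end{defn}

These are the operators of \cite{BL} for the boundary space $\partial\Hi=\Hi$ and the boundary operator $X_K$. Completing the square in \eqref{eq:h} gives
\begin{equation}\label{eq:fact}
h_K(\chi,\psi)=\big\langle(1-G_K)\chi,(1-G_K)\psi\big\rangle_1+Y_K(\chi,\psi)+V_2(\chi,\psi).
\end{equation}

\section{Estimates on a Momentum Shell}\label{sec:shell}

We now bound the change of $W_K$, $G_K$ and $T_K$ when one shell of momenta is added. In this section and in Sections~\ref{sec:lower} and~\ref{sec:compare}, $\Lambda$ is a large number and
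\begin{equation}\label{eq:range}
\Lambda^{-1/128}\le\kappa\le1\le K\le\Lambda .
\end{equation}

\begin{nota}
We write $a\lesssim b$ if $a\le(\log\Lambda)^cb$ for all $\Lambda\ge\Lambda_0$. Here $c$ and $\Lambda_0$, like the constants $C$, depend only on $M$, the charges and the constants in Assumption~\ref{asu}.

A \emph{shell} $(K',K)$ is a set $K'<|k|\le K$ with either $1\le K'\le K\le2K'$ or $(K',K)=(\kappa,1)$. The set $\kappa<|k|\le K$ is a union of $O(\log\Lambda)$ shells. A superscript $\Delta$ denotes the increment over a shell, as in $X^\Delta=X_K-X_{K'}$, where $X_\kappa=0$. Finally,
\[
N=\int_{|k|>\kappa}a_k^*a_k\,dk,\qquad \cM_K=\int_{\kappa<|k|\le K}|k|\,a_k^*a_k\,dk,\qquad \nu_K=1+\cM_K/K .
\]
Note that $N\le H_f/\kappa$, $\nu_K\le1+N$ and $\nu_K\le1+H_f/K$.
\end{nota}

\begin{lem}\label{lem:W}
Elementary operators satisfy $\|S_K\psi\|\lesssim\|(1+\cM_K)^{1/2}\psi\|$. Moreover,
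\[
|W_K(\chi,\psi)|\lesssim\|\chi\|_1\|\psi\|_1,\qquad
|W^\Delta(\chi,\psi)|\lesssim K^{-1/4}\|\nu_K^{1/2}\chi\|_{7/8}\|\nu_K^{1/2}\psi\|_{7/8}.
\]
\end{lem}

\begin{proof}
Let $0\le s<1$. We insert $\jp p^{-s}\jp p^s$ next to $\psi$ and apply the Cauchy--Schwarz inequality in $k$. For the first type we use $\int|k|\,\|a_k\xi\|^2dk=\|\cM_K^{1/2}\xi\|^2$, and for the second $\int|u|\,dk\lesssim1$. In both cases
\[
|\langle\chi,S^\Delta\psi\rangle|^2\lesssim\Big\langle\chi,\int_{K'<|k|\le K}\frac{dk}{|k|^2\jp{p-\iota k}^{2s}}\,\chi\Big\rangle\,\big\|(1+\cM_K)^{1/2}\jp p^s\psi\big\|^2 ,
\]
where $\iota k\in\R^{2M}$ has the entry $k$ in one slot, or the entries $k,-k$ in two slots. Distinguishing $|p|\le4K$ from $|p|>4K$, we see that the integral is $\lesssim(K+\jp p)^{-2s}$. Thus
\begin{equation}\label{eq:S}
\big\|(K+\jp p)^sS^\Delta\psi\big\|\lesssim\big\|(1+\cM_K)^{1/2}\jp p^s\psi\big\| .
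\end{equation}
Summing over shells with $s=0$ proves the bounds on $S_K$ and $W_K$.

Now take $s=7/8$ and use $1+\cM_K\le K\nu_K$. This gives
\[
\|\jp p^{1/8}S^\Delta\psi\|\lesssim K^{-1/4}\|\nu_K^{1/2}\psi\|_{7/8},\qquad\|S^\Delta\psi\|\lesssim K^{-3/8}\|\nu_K^{1/2}\psi\|_{7/8}.
\]
The first inequality bounds the terms of $W^\Delta$ that contain $p_{j,l}$. Each remaining term has one factor $S^\Delta$. Its other factor is bounded by $\|(1+\cM_K)^{1/2}\chi\|\le K^{1/16}\|\nu_K^{1/2}\chi\|_{7/8}$, or by the same expression in $\psi$.
\end{proof}

For a shell $(K',K)$, let $\Delta$ also denote the set of pairs with $\kappa<|k|,|k'|\le K$ and $\max\{|k|,|k'|\}>K'$. We abbreviate $q=k+k'$ and $t=|k|+|k'|$.

\begin{lem}\label{lem:X}
We have $\|(X^\Delta)^*\chi\|_{-1}\lesssim\min\{\|\nu_K\chi\|,\|\chi\|_1\}$.
\end{lem}

\begin{proof}
Write $\cM=\cM_K$. For $\psi\in\Hi_1$ set $\xi=(\cM+K)^{-1}L^{1/2}\psi$. Then
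\[
a_ka_{k'}\psi=(\cM+t+K)(L+t)^{-1/2}a_ka_{k'}\xi,\qquad\iint_\Delta|k||k'|\,\|a_ka_{k'}\xi\|^2\le\|\cM\xi\|^2\le\|\psi\|_1^2 .
\]
Since $X^\Delta=\sum_j\iint_\Delta\overline{w_j}\,e^{iq\cdot x_j}a_ka_{k'}$, the Cauchy--Schwarz inequality yields
\[
|\langle\chi,X^\Delta\psi\rangle|^2\le C\|\psi\|_1^2\sum_j\Big\langle\chi,\iint_\Delta\frac{(\cM+K)^2\,dk\,dk'}{|k|^2|k'|^2\,(|p_j-q|^2+\cM+1)}\,\chi\Big\rangle .
\]
If $K'\ge1$, we may assume $|k|\ge K/2$ by symmetry. We integrate first in $k$, and then use $\int|k'|^{-2}dk'\lesssim1$. The double integral is therefore
\[
\lesssim(\cM+K)^2\min\{K^{-2},(\cM+1)^{-1}\}.
\]
For the shell $(\kappa,1)$ this bound is immediate. The right side is at most $\nu_K^2$. It is also at most $4(\cM+1)$, as one sees by distinguishing $\cM\le K^2$ from $\cM>K^2$.
\end{proof}

The constant $\Sigma_K$ is the divergent part of $-T_K$, in the following sense.

\begin{lem}\label{lem:T}
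Let $n\ge1$. For $\chi,\psi$ in the spectral subspace $N\le n$,
\[
|(T^\Delta+\Sigma^\Delta)(\chi,\psi)|\lesssim n^2K^{-1/4}\|\chi\|_{7/8}\|\psi\|_{7/8}.
\]
\end{lem}

\begin{proof}
For the shell $(\kappa,1)$ this follows from Lemma~\ref{lem:X}, so let $K'\ge1$. For $0\le s<1$,
\begin{equation}\label{eq:int}
\sup_{z\in\R^2}\iint_\Delta\frac{\jp k^{-s}\,dk\,dk'}{|k||k'|\,(1+|z-q|^2)}\le CK^{-s}\log(1+K).
\end{equation}
To see this, integrate first over the variable that exceeds $K'$. With $s=0$, summation over shells shows that the integral over all $|k|,|k'|\le K$ is $\lesssim1$.

From now on $s=7/8$. We have $-T^\Delta=X^\Delta L^{-1}X_K^*+X_{K'}L^{-1}(X^\Delta)^*$. This operator preserves $N$, so we may assume that $\chi$ and $\psi$ have $N=r\le n$. Photons with $|k|\le\kappa$ only add a non-negative parameter to $L$, and we suppress them. In the momentum representation
\[
X_K^*\psi=\frac2{\sqrt{(r+1)(r+2)}}\sum_j\sum_P\psi_{j,P},\qquad\psi_{j,P}=w_j(k_P)\,\psi(p+\iota_jq_P,\hat k_P).
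\]
Here $P$ runs over the two-element subsets of $\{1,\dots,r+2\}$. The momenta with index in $P$ form $k_P$ and have sum $q_P$, the others form $\hat k_P$, and $\iota_j$ is the embedding into the $j$-th slot. Up to complex conjugation and exchange of $\chi$ and $\psi$, we must consider the products $\langle\chi_{i,P},L^{-1}\psi_{j,P'}\rangle$, where the kernel in $\chi_{i,P}$ is restricted to $\Delta$. There are three cases.

\emph{Case $P\ne P'$.} Choose $l\in P\setminus P'$. Then $k_l$ is an argument of $\psi$, so $\jp{k_l}^{s/2}$ is controlled by $L^{s/2}$ acting on $\psi$. By \eqref{eq:int},
\[
|\langle\chi_{i,P},L^{-1}\psi_{j,P'}\rangle|\le\|\jp{k_l}^{-s/2}\chi_{i,P}\|_{-1}\,\|\jp{k_l}^{s/2}\psi_{j,P'}\|_{-1}\lesssim K^{-s/2}\|\chi\|\,\|\psi\|_s .
\]
The number of such terms, multiplied by the normalising factor, is at most $Cn^2$.

\emph{Case $P=P'$, $i=j$.} Terms with $P=P'$ arise only from $X^\Delta L^{-1}X_K^*$. Those with $i=j$ add up to the multiplication operator
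\[
2\sum_j\iint_\Delta\frac{|w_j|^2}{D_j},\qquad D_j=|p-\iota_jq|^2+H_f+t+1 .
\]
Replacing $D_j$ by $D_0=q^2+t+1\ge K/2$ gives $\Sigma^\Delta$. From $|D_j-D_0|\le L+2(LD_0)^{1/2}$ we obtain
\[
|D_j^{-1}-D_0^{-1}|\le C(L/K)^{1/2}(D_j^{-1}+D_0^{-1})
\]
where $L\le K$, and this inequality is trivial where $L>K$. By \eqref{eq:int}, the difference from $\Sigma^\Delta$ is $\lesssim(L/K)^{1/2}$.

\emph{Case $P=P'$, $i\neq j$.} The points $p$, $p+\iota_iq$ and $p+\iota_jq$ have mutual distances at least $|q|$. So at least two of them have length at least $|q|/2$, and
\[
\frac1{(p^2+t)\,\jp{p+\iota_iq}^s\jp{p+\iota_jq}^s}\le\frac C{K\jp q^{2s}}+\frac C{(q^2+K)\jp q^s}.
\]
For fixed $q$, the integral of $|w_iw_j|$ over the pairs in $\Delta$ with sum $q$ is bounded by $C$. Integrating over $|q|\le2K$ bounds these terms by $C(K^{1-2s}+K^{-s/2})\|\chi\|_s\|\psi\|_s$.
\end{proof}

We collect the consequences that are used below.

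\begin{cor}\label{cor:shell}
We have $|I_K(\chi,\psi)|\lesssim\|\chi\|_1\|\psi\|_1$ and $\|G_K\chi\|_1\lesssim\|\chi\|_1$. For $\chi,\psi$ with $N\le n$, and $s\le1$,
\begin{align*}
\|G_K\chi\|_1&\lesssim n\|\chi\|,&\|G^\Delta\chi\|_s&\lesssim nK^{(s-1)/2}\|\chi\|,\\
|Y_K(\chi,\psi)|&\lesssim n^2\|\chi\|_{7/8}\|\psi\|_{7/8},&|Y^\Delta(\chi,\psi)|&\lesssim n^2K^{-1/4}\|\chi\|_{7/8}\|\psi\|_{7/8}.
\end{align*}
\end{cor}

\begin{proof}
On the range of $G^\Delta$ we have $L\ge K/2$, so the bound on $G^\Delta$ follows from Lemma~\ref{lem:X}. The bound on $Y^\Delta$ follows from Lemmas~\ref{lem:W} and~\ref{lem:T}. The other bounds are obtained by summing the three lemmas over shells.
\end{proof}

\section{Removal of the Cutoff}\label{sec:limit}

We first prove a lower bound that loses only powers of $\log\Lambda$. We then show that the resolvents for neighbouring cutoffs differ by a negative power of $\Lambda$, which absorbs this loss.

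\subsection{A lower bound}\label{sec:lower}

The idea of using positivity with a cutoff adapted to the size of the field goes back to Nelson \cite{Ne66} and Glimm \cite{Gl}. Our way of splitting a vector is a simple form of the localisation of large matrices of Lieb and Solovej \cite{LSo}.

\begin{prop}\label{prop:lower}
There is a $c$ such that, for large $\Lambda$ and all $\kappa,K$ as in \eqref{eq:range}, the number $m=(\log\Lambda)^c$ satisfies
\[
h_K+m\ge m^{-1}L .
\]
\end{prop}

\begin{proof}
Set $\hat h_K=L+I_K$. Let $Q_\pm=(p_j-A_j)_1\pm i(p_j-A_j)_2$. As in \cite{AC}, $Q_\pm^*Q_\pm=(p_j-A_j)^2\mp B_j$. Since $|\gamma_j|\le1$, the operator $(p_j-A_j)^2-\gamma_jB_j$ is a convex combination of $Q_+^*Q_+$ and $Q_-^*Q_-$. We have $\|(p_{j,1}\pm ip_{j,2})\psi\|=\|p_j\psi\|$ and $\|\bh_j\|^2\le CK$. Hence \eqref{eq:Pi} and Lemma~\ref{lem:W} give
\[
\|p_j\psi\|^2\lesssim\|Q_\pm U_K\psi\|^2+\|H_f^{1/2}\psi\|^2+K\|\psi\|^2 .
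\]
Also $U_K^*H_fU_K\ge\frac12H_f-CK$ and $E_K+\Sigma_K\le CK$. It follows that $L\lesssim\hat h_K+CK$.

Using this and Section~\ref{sec:shell}, we fix a power $\tau\ge\log\Lambda$ of $\log\Lambda$ such that
\begin{gather}
\hat h_K\ge\tau^{-1}L-\tau K,\qquad|I_K(\chi,\psi)|\le\tau\|\chi\|_1\|\psi\|_1,\label{eq:crude}\\
|(\hat h_K-\hat h_{K/2})(\psi,\psi)|\le\tau K^{-1/4}\|\nu_K^{1/2}\psi\|_1^2+\tau\|\nu_K\psi\|\,\|\psi\|_1\qquad(K\ge2).\label{eq:step}
\end{gather}
Define $\epsilon(K,\beta)=\min\{0,\inf\spec(\hat h_K-\beta L)\}$. We claim that, for a suitable constant $C_1$,
\begin{equation}\label{eq:rec}
\epsilon(K,\beta)\ge\epsilon(K/2,\beta')-3\tau^{13}\qquad\text{if }\ K\ge\tau^{32},\quad\beta':=\beta+C_1\tau^{-3}\le\frac1{2\tau}.
\end{equation}

Let $\psi\in\Hi_1$. By the pigeonhole principle there is an $\mathcal E\in[\tau^4K,2\tau^4K]$ such that the part $\psi_\circ$ of $\psi$ in the window $|H_f-\mathcal E|\le2K$ obeys $\|\psi_\circ\|_1^2\le C\tau^{-4}\|\psi\|_1^2$. Split $\psi=\psi_<+\psi_>$ according to $H_f\le\mathcal E$ and $H_f>\mathcal E$. The operator $I_K$ changes $H_f$ by at most $2K$. So only $\psi_\circ$ enters the cross term, and \eqref{eq:crude} gives
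\[
|\hat h_K(\psi_<,\psi_>)|\le C\tau^{-3}\|\psi\|_1^2 .
\]
On $\psi_>$ we have, again by \eqref{eq:crude},
\[
(\hat h_K-\beta'L)(\psi_>,\psi_>)\ge\big(\tfrac12\tau^3K-\tau K\big)\|\psi_>\|^2\ge0 .
\]
On $\psi_<$ we have $\nu_K\le3\tau^4$, so \eqref{eq:step} gives
\[
|(\hat h_K-\hat h_{K/2})(\psi_<,\psi_<)|\le4\tau^{-3}\|\psi_<\|_1^2+3\tau^{13}\|\psi_<\|^2 .
\]
These three bounds prove \eqref{eq:rec}.

We start from $\beta=1/(4\tau)$ and apply \eqref{eq:rec} until the cutoff is below $\tau^{32}$. This takes at most $2\tau$ steps, so $\beta$ stays below $1/(2\tau)$. At the end we use \eqref{eq:crude}, and obtain $\hat h_K\ge L/(4\tau)-2\tau^{33}$. Finally, $\Sigma_K\ge0$, $V_2\geq0$ and $|V_1|\le L/(8\tau)+C\tau^7$. The claim follows with $m=\tau^{34}$.
\end{proof}

We keep this $m$ from now on.

\subsection{Neighbouring cutoffs}\label{sec:compare}

We will use the identity
\begin{equation}\label{eq:res}
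(\mathsf A+z)^{-1}-(\mathsf B+z)^{-1}=\frac{\mathsf A+m}{\mathsf A+z}\Big((\mathsf A+m)^{-1}-(\mathsf B+m)^{-1}\Big)\frac{\mathsf B+m}{\mathsf B+z}
\end{equation}
for self-adjoint operators $\mathsf A,\mathsf B$.

\begin{prop}\label{prop:compare}
Let $\kappa$ satisfy \eqref{eq:range}, let $\Lambda/2\le\Lambda'\le\Lambda$, and suppose that $0\le V_2-c_0\le\Lambda^{1/8}$ for some constant $c_0\ge0$. Then, uniformly in $c_0$,
\[
\|(h_\Lambda+m)^{-1}-(h_{\Lambda'}+m)^{-1}\|\lesssim\Lambda^{-1/256}.
\]
The same bound holds with $H_K-E_K$ in place of $h_K$.
\end{prop}

\begin{proof}
By \eqref{eq:res} with $z=m+c_0$ we may assume $c_0=0$. Let $\Psi,\Phi$ be unit vectors, and set $\psi_0=(h_\Lambda+m)^{-1}\Psi$ and $\chi_0=(h_{\Lambda'}+m)^{-1}\Phi$. By Proposition~\ref{prop:lower}, $\|\psi_0\|_1,\|\chi_0\|_1\le m$.

We first truncate the photon number. Let $n=\lceil\Lambda^{1/64}\rceil$, so that $(\kappa n)^{-1/2}\le\Lambda^{-1/256}$. There is an integer $n'\in[n,2n]$ such that the part of $\psi_0$ with $|N-n'|\le2$ has $\Hi_1$-norm at most $Cn^{-1/2}m$. Let $\mathcal P$ be the projection onto $N\le n'$, and $\psi=\mathcal P\psi_0$. For $\xi\in\Hi_1$,
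\[
(h_\Lambda+m)(\xi,\psi)=\langle\mathcal P\xi,\Psi\rangle+I_\Lambda(\mathcal P^\perp\xi,\mathcal P\psi_0)-I_\Lambda(\mathcal P\xi,\mathcal P^\perp\psi_0).
\]
The operator $I_\Lambda$ changes $N$ by at most two, and $\|\mathcal P^\perp\xi\|\le(\kappa n)^{-1/2}\|\xi\|_1$. Hence
\begin{equation}\label{eq:trunc}
|(h_\Lambda+m)(\xi,\psi)-\langle\xi,\Psi\rangle|\lesssim\Lambda^{-1/256}\|\xi\|_1,\qquad\|\psi-\psi_0\|\lesssim\Lambda^{-1/256}.
\end{equation}
In the same way we truncate $\chi_0$ to a vector $\chi$ with $N\le2n$. It satisfies \eqref{eq:trunc} with $h_{\Lambda'}$, $\Phi$ and $\chi_0$.

Next we adapt the singular part of each vector to the other cutoff. With $G^\Delta=G_\Lambda-G_{\Lambda'}$, put
\[
\chi'=\chi+G^\Delta\chi,\qquad\psi'=\psi-G^\Delta\psi .
\]
Then $\|\chi'\|_1,\|\psi'\|_1\lesssim1$, and
\[
(1-G_\Lambda)\chi'=(1-G_{\Lambda'})\chi-G_\Lambda G^\Delta\chi,\qquad(1-G_{\Lambda'})\psi'=(1-G_\Lambda)\psi+G_{\Lambda'}G^\Delta\psi .
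\]
In the factorisation \eqref{eq:fact} the leading terms therefore cancel, and we find
\begin{align*}
(h_\Lambda+m)(\chi',\psi)&-(h_{\Lambda'}+m)(\chi,\psi')\\
={}&-\langle G_\Lambda G^\Delta\chi,(1-G_\Lambda)\psi\rangle_1-\langle(1-G_{\Lambda'})\chi,G_{\Lambda'}G^\Delta\psi\rangle_1+Y^\Delta(\chi,\psi)\\
&+(Y_\Lambda+V_2+m)(G^\Delta\chi,\psi)+(Y_{\Lambda'}+V_2+m)(\chi,G^\Delta\psi).
\end{align*}
By Corollary~\ref{cor:shell}, the right side is
\[
\lesssim n^2\Lambda^{-1/2}+n^2\Lambda^{-1/4}+n^3\Lambda^{-1/16}+n\Lambda^{1/8-1/2}\lesssim\Lambda^{-1/64}.
\]
By \eqref{eq:trunc} and $\|G^\Delta\chi\|+\|G^\Delta\psi\|\lesssim n\Lambda^{-1/2}$, the left side equals $\langle\chi_0,\Psi\rangle-\langle\Phi,\psi_0\rangle$ up to an error $\lesssim\Lambda^{-1/256}$. This proves the first claim.

For the second, write $U_\Lambda=U_{\Lambda'}e^Z$, where $Z$ is the part of the exponent that belongs to the shell. Then $\|(e^Z-1)\xi\|\le\|Z\xi\|\le C\Lambda^{-1/2}\|\xi\|_1$. So conjugation by $e^Z$ changes $(h_\Lambda+m)^{-1}$ by at most $Cm\Lambda^{-1/2}$ in norm.
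\end{proof}

\subsection{Soft photons}

For $\kappa=0$ the vector potential is not $H_f^{1/2}$-bounded. However, the softest modes are almost constant on a large region, and there they can be gauged away as in \cite{PF}. The same localisation allows for unbounded $V_2$.

We need one more estimate. Let $\kappa$ be as in \eqref{eq:range}. Let $Z$ be a symmetric operator that acts by multiplication in $x$ and otherwise only on photons with $|k|\le\kappa$. Then $\langle\alpha_j^*\chi,Z\psi\rangle=\langle Z\chi,\alpha_j\psi\rangle$, so \eqref{eq:Pi} and Lemma~\ref{lem:W} give
\begin{equation}\label{eq:Z}
|\langle\Pi_j\chi,Z\psi\rangle|\lesssim\|\chi\|_1\|Z\psi\|+\|Z\chi\|\,\|(1+\cM_K)^{1/2}\psi\| .
\end{equation}

\begin{prop}\label{prop:soft}
Let $\kappa\in[0,1]$ and let $V$ satisfy Assumption~\ref{asu}. For large $\Lambda$ and $\Lambda/2\le\Lambda'\le\Lambda$ we have $H_{\Lambda'}^\kappa-E_{\Lambda'}^\kappa+m\ge1/(4m)$ and
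\[
\|(H_\Lambda^\kappa-E_\Lambda^\kappa+m)^{-1}-(H_{\Lambda'}^\kappa-E_{\Lambda'}^\kappa+m)^{-1}\|\lesssim\Lambda^{-1/256}.
\]
\end{prop}

\begin{proof}
Let $\ell=\Lambda^{1/256}$, $\sigma=\max\{\kappa,\ell^{-2}\}$ and $K\in\{\Lambda,\Lambda'\}$. In this proof $U_K$, $\Pi_j$ and $\cM_K$ refer to the infrared cutoff $\sigma$. We write $A_j^<(\cdot)$ and $B_j^<(\cdot)$ for the fields of the modes $\kappa<|k|\le\sigma$. These modes, if there are any, have $|k|\le\ell^{-2}$. Set $\tilde h=U_K^*(H_K^\kappa-E_K^\sigma)U_K$.

Choose a real $\eta\in C_c^\infty(\R^{2M})$ such that the functions $\eta_y(x)=\eta((x-y)/\ell)$, $y\in\ell\mathbb Z^{2M}$, satisfy $\sum_y\eta_y^2=1$. Let $\mathcal O_y$ be a ball of radius $C\ell$ around $y$ that contains the $\ell$-neighbourhood of the support of $\eta_y$. Let $V_2^y$ be $V_2$ truncated from below and above at its infimum and supremum over $\mathcal O_y$. Its oscillation is at most $C\ell$. Hence Propositions~\ref{prop:lower} and~\ref{prop:compare} apply to the operator $h^y$, defined as $h_K$ with infrared cutoff $\sigma$ and potential $V_1+V_2^y$. Define
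\[
\Theta_y=\exp\Big(i\sum_j(x_j-y_j)\cdot A_j^<(y_j)\Big),\qquad J\psi=(\psi_y)_y=(\Theta_y^*\eta_y\psi)_y .
\]
The map $J:\Hi\to\bigoplus_y\Hi$ is an isometry. It does not depend on $K$, and it commutes with $U_K$ and $\cM_K$. We claim that, on the respective form domains,
\begin{equation}\label{eq:J}
\Big|\tilde h(J^*\xi,\psi)-\sum_yh^y(\xi_y,\psi_y)\Big|\lesssim\ell^{-1}\|\xi\|_1\|J\psi\|_1 .
\end{equation}

All forms are local in $x$. After multiplying $\xi_y$ by a cutoff function, we may therefore assume that it is supported in $\mathcal O_y$. We have $\Theta_y^*a_k\Theta_y=a_k+u_x(k)$, where $u_x$ is supported in $|k|\le\ell^{-2}$ and $|u_x|\le C\ell|k|^{-1/2}$ for $x\in\mathcal O_y$. Put $d_j=A_j^<(x_j)-A_j^<(y_j)$. On $\mathcal O_y$,
\[
\Theta_y^*\tilde h\Theta_y-h^y=\sum_j\big(d_j^2-\Pi_j\cdot d_j-d_j\cdot\Pi_j-\gamma_jB_j^<(x_j)\big)+\int|k|\big(\overline{u_x}a_k+u_xa_k^*+|u_x|^2\big)dk .
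\]
The operators $d_j$, $B_j^<$ and the linear part of the last integral are fields whose form factors are bounded by $C\ell|k|^{1/2}$ and supported in $|k|\le\ell^{-2}$. So they map $\Hi_1$ to $\Hi$ with norm at most $C\ell^{-1}$. Also $\int|k||u_x|^2\le C\ell^{-2}$. With \eqref{eq:Z} we get
\[
|\tilde h(\Theta_y\xi_y,\eta_y\psi)-h^y(\xi_y,\psi_y)|\lesssim\ell^{-1}\|\xi_y\|_1\|\psi_y\|_1 .
\]
Moving $\eta_y$ to the other side produces
\[
\tilde h(\eta_y\Theta_y\xi_y,\psi)-\tilde h(\Theta_y\xi_y,\eta_y\psi)=\sum_j\big\langle\big(-2i\nabla_j\eta_y\cdot(\Pi_j-d_j)-\nabla_j^2\eta_y\big)\xi_y,\Theta_y^*\psi\big\rangle .
\]
By \eqref{eq:Z}, this is $\lesssim\ell^{-1}\|\xi_y\|_1\|1_{\mathcal O_y}(1+\cM_K)^{1/2}\psi\|$. The balls $\mathcal O_y$ have bounded overlap and $\|(1+\cM_K)^{1/2}\psi\|\le\|J\psi\|_1$. Summing over $y$ proves \eqref{eq:J}.

Taking $\xi=J\psi$ and using Proposition~\ref{prop:lower}, we find $(\tilde h+m)(\psi,\psi)\ge\|J\psi\|_1^2/(2m)$. Taking $\psi=(\tilde h+m)^{-1}\Psi$ and $\xi=\bigoplus_y(h^y+m)^{-1}J\Phi$, we then find
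\[
\Big\|(\tilde h+m)^{-1}-J^*\bigoplus_y(h^y+m)^{-1}J\Big\|\lesssim\ell^{-1}.
\]
We conjugate by $U_K$, subtract the relations for $K=\Lambda$ and $K=\Lambda'$, and apply Proposition~\ref{prop:compare} for each $y$. This gives the result with $E_K^\sigma$ in place of $E_K^\kappa$. By Remark~\ref{rem:E}, these numbers differ by at most $C\ell^{-2}$.
\end{proof}

\subsection{Convergence}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $M\ge1$, $e_1,\dots,e_M\in\R$ and $\kappa\in[0,1]$, and let Assumption~\ref{asu} hold. Let $H_\Lambda$ be the Pauli--Fierz Hamiltonian of Setting~\ref{sett}, and $E_\Lambda$ the number \eqref{eq:E}. Then there exist a semibounded self-adjoint operator $H$ on $\Hi$ and constants $C,z_0$ such that, for all large $\Lambda$ and all $z\ge z_0$,
\[
H_\Lambda-E_\Lambda+z_0\ge1,\qquad\big\|(H_\Lambda-E_\Lambda+z)^{-1}-(H+z)^{-1}\big\|\le C\Lambda^{-1/300}.
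\]
In particular, $\inf\spec H_\Lambda-E_\Lambda$ converges to $\inf\spec H$.
\end{thm}

\begin{proof}
Write $H_\Lambda'=H_\Lambda-E_\Lambda$. Let $\psi$ be smooth and compactly supported in $x$, with finitely many photons of bounded momenta. Set $\psi_\Lambda=U_\Lambda\psi$, where $U_\Lambda$ is formed with infrared cutoff $1$. The fields of the modes $|k|\le1$ map $\psi$ to fixed vectors in $\Hi$. So Corollary~\ref{cor:shell}, Remark~\ref{rem:E} and \eqref{eq:Z} give
\begin{equation}\label{eq:trial}
H'_\Lambda(\psi_\Lambda,\psi_\Lambda)\lesssim C_\psi .
\end{equation}
In particular, $\epsilon_\Lambda=\inf\spec H'_\Lambda$ satisfies $0<\epsilon_\Lambda+m\lesssim1$. Since $\|(H'_\Lambda+m)^{-1}\|=(\epsilon_\Lambda+m)^{-1}$, Proposition~\ref{prop:soft} implies $|\epsilon_\Lambda-\epsilon_{\Lambda'}|\lesssim\Lambda^{-1/256}$ for $\Lambda/2\le\Lambda'\le\Lambda$. This is summable over dyadic scales, so $H'_\Lambda+z_0\ge1$ for some fixed $z_0\ge1$.

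For $z\ge z_0$ the outer factors in \eqref{eq:res} have norm at most $1+m$. Summing over dyadic scales once more, we find bounded self-adjoint operators $R(z)$ with
\[
\|(H'_\Lambda+z)^{-1}-R(z)\|\le C\Lambda^{-1/300}\qquad\text{for all }z\ge z_0 .
\]
They satisfy the resolvent identity. They are therefore the resolvents of a self-adjoint operator $H\ge1-z_0$, provided that their common range is dense.

To check this, take $z=\Lambda^{1/600}$. By \eqref{eq:trial},
\[
\|z(H'_\Lambda+z)^{-1}\psi_\Lambda-\psi_\Lambda\|\le Cz^{-1/2}\|(H'_\Lambda+z_0)^{1/2}\psi_\Lambda\|\to0 .
\]
Moreover $z\|(H'_\Lambda+z)^{-1}-R(z)\|\to0$ and $\psi_\Lambda\to U_\infty\psi$. Hence $zR(z)U_\infty\psi\to U_\infty\psi$. Since the vectors $U_\infty\psi$ are dense, so is the range.
\end{proof}

We have not tried to optimise the exponent $1/300$.

\section{The Interior-Boundary Condition}\label{sec:ibc}

In this section we describe the action of $H$ and the singularities of the vectors in its domain. To have $L$ available as a reference operator, we fix $\kappa>0$ and take $V_2=0$. Let $h=U_\infty^*HU_\infty$, and let $\psi^{(n)}$ be the component of $\psi$ with $N=n$.

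We apply the estimates of Section~\ref{sec:shell} to dyadic shells, with $\Lambda=K$. They show that on each subspace $N\le n$ the limits
\[
G=\lim G_\Lambda:\Hi\to\Hi_{7/8},\qquad X=\lim X_\Lambda:\Hi_s\to\Hi\quad(s>1),\qquad Y=\lim Y_\Lambda:\Hi_{7/8}\to\Hi_{-7/8}
\]
exist in norm. The forms $T_\Lambda+\Sigma_\Lambda$ converge in the same sense as $Y_\Lambda$.

\begin{thm}\label{thm:ibc}
Every $\psi\in D(h)$ lies in $\Hi_s$ for all $s<1$, and satisfies the interior-boundary condition
\[
\varphi^{(n)}:=\psi^{(n)}-G\psi^{(n-2)}\in\Hi_s\qquad\text{for all }n\ge0\text{ and }s<9/8,
\]
where $\psi^{(-1)}=\psi^{(-2)}=0$. The operator $h$ acts by
\[
(h\psi)^{(n)}=L\varphi^{(n)}+X\varphi^{(n+2)}+(Y\psi)^{(n)} .
\]
\end{thm}

\begin{proof}
Let $\Psi=(h+z_0)\psi$ and $\psi_\Lambda=(h_\Lambda+z_0)^{-1}\Psi$, where $\Lambda$ runs over the powers of two. Then $\psi_\Lambda\to\psi$. By Propositions~\ref{prop:lower} and~\ref{prop:compare} and by \eqref{eq:res},
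\[
\|\psi_\Lambda\|_1\lesssim\|\Psi\|,\qquad\|\psi_\Lambda-\psi_{\Lambda/2}\|\lesssim\Lambda^{-1/256}\|\Psi\| .
\]
By interpolation, $\psi_\Lambda\to\psi$ in $\Hi_s$ for every $s<1$.

According to \eqref{eq:fact}, the vector $\varphi_\Lambda=(1-G_\Lambda)\psi_\Lambda$ solves
\begin{equation}\label{eq:reg}
L\varphi_\Lambda+X_\Lambda\varphi_\Lambda+(Y_\Lambda+z_0)\psi_\Lambda=\Psi .
\end{equation}
We now let constants depend on $n$ and $\Psi$. Corollary~\ref{cor:shell} gives $\|X_\Lambda\varphi_\Lambda^{(n+2)}\|\lesssim\|\varphi_\Lambda\|_1\lesssim1$ and $\|(Y_\Lambda\psi_\Lambda)^{(n)}\|_{-7/8}\lesssim1$. Hence $\|\varphi_\Lambda^{(n)}\|_{9/8}\lesssim1$. Also $\|\varphi^{(n)}_\Lambda-\varphi^{(n)}_{\Lambda/2}\|\lesssim\Lambda^{-1/256}$. By interpolation, $\varphi_\Lambda^{(n)}\to\varphi^{(n)}$ in $\Hi_s$ for $s<9/8$. We can thus pass to the limit in each component of \eqref{eq:reg}.
\end{proof}

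The interaction does not disappear in the limit. In the two physically relevant cases, no non-zero vector in the domain has finite free energy.

\begin{cor}\label{cor:sing}
Suppose that some $e_j\neq0$, and that either $\gamma_j=0$ for all $j$ or $|\gamma_j|=1$ for all $j$. Then $D(H)\cap\Hi_1=\{0\}$.
\end{cor}

\begin{proof}
For $\xi\in\Hi_{7/8}$ with $N=n$ we have, uniformly in $\Lambda$,
\begin{equation}\label{eq:Gnorm}
\|G_\Lambda\xi\|_1^2=-T_\Lambda(\xi,\xi)=\Sigma_\Lambda\|\xi\|^2+O(\|\xi\|_{7/8}^2).
\end{equation}

First let all $\gamma_j=0$. Then $H=h$, and the region $|k+k'|\le|k|/2$ in \eqref{eq:E} shows that $\Sigma_\Lambda\to\infty$. If $\psi\in D(H)\cap\Hi_1$, then $G\psi^{(n)}\in\Hi_1$ by Theorem~\ref{thm:ibc}. Let $\mathcal P_\Lambda$ project onto the vectors without photons of momentum larger than $\Lambda$. Then $G_\Lambda\mathcal P_\Lambda\psi^{(n)}=\mathcal P_\Lambda G\psi^{(n)}$ is bounded in $\Hi_1$, and \eqref{eq:Gnorm} forces $\psi^{(n)}=0$.

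Now let all $|\gamma_j|=1$. Then $(k^\perp-i\gamma_jk)\cdot(k'^\perp-i\gamma_jk')=0$, and so
\begin{equation}\label{eq:null}
|w_j(k,k')|^2\le\frac C{|k||k'|}\big(\jp k^{-2}+\jp{k'}^{-2}\big).
\end{equation}
Thus $\Sigma_\Lambda$ is bounded. By \eqref{eq:Gnorm} and Theorem~\ref{thm:ibc}, every $\psi\in D(h)$ has all its components in $\Hi_1$. If also $U_\infty\psi\in\Hi_1$, then
\[
\int_{|k|>\kappa}|k|\,\|a_k\psi^{(n+1)}+F_x(k)\psi^{(n)}\|^2dk<\infty ,
\]
with $F_x$ as in the proof of Lemma~\ref{lem:gross}. But $\int|k||F_x(k)|^2dk=\infty$ whenever the $x_j$ are distinct, since the diagonal terms diverge while the oscillating ones converge. Hence $\psi^{(n)}=0$.
\end{proof}

\section{Applications}\label{sec:appl}

We return to the model without infrared cutoff, $\kappa=0$.

\subsection{Electrons}

For particles of spin $\frac12$, the number $\gamma_j$ is replaced by $\frac g2\sigma_j^3$. These matrices commute with the Hamiltonian. Changing the sign of $\gamma_j$ conjugates $w_j$, so $E_\Lambda$ is the same for all spin configurations. Theorem~\ref{thm:main} therefore holds for $|g|\le2$ on the space with spin and, for identical particles, on its antisymmetric subspace. For the Pauli value $g=2$, the sequence $\Sigma_\Lambda$ converges by \eqref{eq:null}. The ground state energy of $M$ electrons is then
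\[
\inf\spec H_\Lambda=\frac{Me^2}{4\pi}\log\Lambda+\mathrm{const}+o(1).
\]

\subsection{Neutral Coulomb systems}

The electrostatic energy in planar electrodynamics is $V=-\frac1{2\pi}\sum_{i<j}e_ie_j\log|x_i-x_j|$. If $\sum_je_j=0$, then
\[
V_2=-\frac1{8\pi}\sum_{i,j}e_ie_j\log\big(1+|x_i-x_j|^2\big)=\frac1{8\pi}\int_0^\infty\sum_{i,j}e_ie_j\exp\big(-t-t|x_i-x_j|^2\big)\frac{dt}t
\]
is Lipschitz continuous and non-negative. The remainder satisfies $|V-V_2|\le C\sum_{i<j}|x_i-x_j|^{-1}\le C\jp p$, by Kato's inequality. So Theorem~\ref{thm:main} constructs the Hamiltonian of a neutral system with its full Coulomb interaction and no cutoff of any kind.

\subsection{The range of the gyromagnetic factor}

Theorem~\ref{thm:main} does not extend to $|\gamma|>1$ for all charges. The mechanism is the magnetic collapse known in three dimensions from \cite{FLL}. Take $M=1$ and $V=0$. A constant field of strength $\operatorname{sgn}\gamma$ has lowest Landau level $1-|\gamma|<0$. We truncate an eigenfunction, and truncate and mollify the stream function of the field. This gives a normalised $\chi\in C_c^\infty(\R^2)$ and a divergence-free Schwartz field $\mathcal A$, with Fourier support in some ball $|k|\le R$, such that
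\[
\mathcal E:=\big\langle\chi,\big((p-\mathcal A)^2-\gamma\curl\mathcal A\big)\chi\big\rangle+\frac1{2e^2}\|\curl\mathcal A\|^2<0
\]
for all large $|e|$. Let $s=\Lambda/R$, and take the product of $s\chi(s\,\cdot)$ with the coherent state whose vector potential is $s\mathcal A(s\,\cdot)$. Its energy is $s^2\mathcal E+e^2\Lambda/4\pi$. Since $E_\Lambda=O(\Lambda)$, the operators $H_\Lambda-E_\Lambda$ are not uniformly bounded from below.

\end{document}
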